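\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\newcommand{\mm}{\mathfrak m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lin}{lin}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{\bf Remark}

\title{Koszul cocycles and the linear strand of Veronese subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The linear strand of a graded algebra consists of its quadratic
relations and their iterated linear syzygies. We show that, in
characteristic $0$ and for $c\gg0$, the linear strand of the $c$-th
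Veronese subring of a polynomial ring in $n$ variables has length
exactly $\binom{n+c-2}{n-1}+n-3$. The corresponding statement holds
for the Veronese modules. This proves the weight one case of the
conjecture of Ein and Lazarsfeld on Veronese syzygies in large degree,
for projective spaces of every dimension.
\end{abstract}

\maketitle

\section{Introduction}

The resolution of a sufficiently positive embedding of a projective
variety starts with quadrics and their linear syzygies. Two numbers
measure how far this behavior extends. Let $R$ be the quotient of a
polynomial ring $T$ by a homogeneous ideal without linear forms. The
\emph{Green-Lazarsfeld index} of $R$ says for how many steps all
syzygies are linear. The \emph{length of the linear strand},
$$
\lin(R)=\max\{i:\beta^T_{i,i+1}(R)\neq0\},
$$
says for how many steps there is any linear syzygy at all. For a curve
of large degree the second number is determined by the gonality. This
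was conjectured by Green and Lazarsfeld and proved by Ein and
Lazarsfeld \cite{EL2}.

In this paper we compute it for the Veronese embeddings of
$\PP^{n-1}$ of large degree. Let $S=K[X_1,\dots,X_n]$, where $K$ is a
field. For $0\leq k<c$ consider the Veronese module
$V_S(c,k)=\bigoplus_iS_{k+ic}$ over $T=\Sym(S_c)$, generated in degree
$0$. Thus $V_S(c,0)$ is the Veronese subring $S^{(c)}$. The
Green-Lazarsfeld index of $S^{(c)}$ has been studied by Green
\cite{G2}, Ottaviani and Paoletti \cite{OP}, and Bruns, Conca and
R\"omer \cite{BCR}, whose notation we use.

For every row of the Betti table of $V_S(c,k)$, Ein and Lazarsfeld
\cite{EL1} found an explicit interval of non-zero entries; see also
\cite{EEL} and \cite[Theorem 2.1]{EL3}. For the linear strand their
theorem says that, if $c\geq k+2$, then
$\beta^T_{i,i+1}(V_S(c,k))\neq0$ for
\begin{equation}\label{range}
k+1\leq i\leq\binom{n+c-2}{n-1}+\binom{n+k-1}{n-2}-2 .
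\end{equation}
They conjectured that their intervals are optimal
\cite[Conjecture 2.3]{EL3}. The lower end of (\ref{range}) is optimal
by Green's theorem \cite{G2}, so the problem is the upper end. It is
known to be optimal for $n\leq3$. Park \cite{P1,P2} determined the
order of magnitude of the gaps at both ends of all rows. For $n\geq4$
and $k=0$, Kemeny \cite{Ke} gives vanishing for
$i\geq\binom{n+c-2}{n-1}+\binom{n+c-3}{n-3}$, which leaves an interval
of order $c^{n-3}$ undecided.

Fix $n\geq3$ and $k\geq0$, and let $\chara K=0$ and $c\gg0$. We prove
the following.

\begin{itemize}
\item[(i)] $\beta^T_{i,i+1}(V_S(c,k))\neq0$ if and only if $i$ lies in
the range (\ref{range}); see Theorem \ref{thm:main}.
\item[(ii)] In particular,
$$
\lin(S^{(c)})=\binom{n+c-2}{n-1}+n-3 .
$$
\end{itemize}

The number in (ii) is the one that the Green-Lazarsfeld non-vanishing
theorem \cite[Appendix]{G1} attaches to the decomposition
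$\mathcal O(c)=\mathcal O(1)\otimes\mathcal O(c-1)$. So (ii) is an
analogue of the gonality theorem for projective space. For $\PP^3$ it
completes the determination of the ends of all rows; see Corollary
\ref{cor:P3}. We do not prove the whole conjecture: $c$ has to be
large in terms of $n$ and $k$, and for $n\geq5$ we do not determine the
ends of the rows $2,\dots,n-3$.

Our method is to project from a point and to sort the forms of degree
$c$ into layers according to their degree in the last variable. In
Section \ref{sec:general} we prove a version of Green's vanishing
theorem for several spaces of forms, with a hypothesis of Hall type
(Lemma \ref{lem:hall}). It gives the sharp bound as soon as a Koszul
cocycle has a non-zero component in which no upper group of layers is
too crowded. In Section \ref{sec:cocycles} we show that the cocycle
equation allows one to move factors from one layer to another
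(Proposition \ref{prop:exchange}). In Section \ref{sec:lowering} we
produce a component that violates the Hall condition only by terms of
lower order. The passage from $c$ to $c-1$ used there is related to the
projection method of Ehbauer \cite{Eh} and Aprodu \cite{Ap}, on which
\cite{Ke} is based. In Section \ref{sec:strand} we remove the remaining
violation by a sequence of moves.

\section{General bounds}\label{sec:general}

In characteristic $0$ the Betti numbers in question do not depend on
the field, so we take $K=\CC$.

Let $E_1,\dots,E_r$ and $F$ be finite-dimensional spaces of polynomial
functions on an affine space, and let
$$
f:\textstyle\bigwedge^{a_1}E_1\otimes\dots\otimes\bigwedge^{a_r}E_r\to F
$$
be a non-zero linear map. We write $E(y)$ for the subspace of the
functions in $E$ that vanish at the point $y$. We say that $f$ is
\emph{covered by} $I\subset\{1,\dots,r\}$ if the following holds for
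all $y$ in a dense open set: $f(\omega)\in F(y)$ whenever $\omega$ is
decomposable and its factors in the spaces $E_i$, $i\in I$, vanish at
$y$. This property is preserved if we restrict to subspaces of the
$E_i$, or fix the arguments in a space $E_j$ with $j\notin I$.

The first lemma is essentially Green's vanishing theorem
\cite[Theorem 3.a.1]{G1}.

\begin{lem}\label{lem:green}
If $f$ is covered by $\{i\}$ for every $i$, then
$\sum_i(\dim E_i-a_i)<\dim F$.
\end{lem}

\begin{proof}
We use induction on the sum. If it is $0$, the claim holds since
$F\neq0$. Otherwise choose $i$ with $a_i<\dim E_i$. If an alternating
$a_i$-form on $E_i$ vanishes on a hyperplane $E_i(y)$, it is divisible
by the evaluation at $y$. The evaluations at the points of any dense
open set span $E_i^*$, so a non-zero form is not divisible by all of
them. Hence there is a point $y$, with $E_i(y)\neq E_i$ and
$F(y)\neq F$, such that $f$ stays non-zero when $E_i$ is replaced by
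$E_i(y)$, and then takes its values in $F(y)$. Apply the induction
hypothesis to this restriction.
\end{proof}

The next lemma has a weaker hypothesis. It is in the spirit of Green's
linear syzygy theorem \cite{G3}.

\begin{lem}\label{lem:hall}
If $f$ is covered by $\{1,\dots,r\}$, then there is an $i$ with
$a_i>0$ and
$$
a_i+\dots+a_r>\dim E_i-\dim F .
$$
\end{lem}

\begin{proof}
Take a counterexample with $\dim F+\sum a_i$ minimal, and omit the
spaces with $a_i=0$. Then
\begin{equation}\label{eq:hall}
a_i+\dots+a_r\leq\dim E_i-\dim F\quad\text{for all }i .
\end{equation}
We have $r>0$, since a non-zero function does not vanish on a dense
set. If $f$ were covered by $\{1,\dots,r-1\}$, fixing suitable
arguments in $E_r$ would give a smaller counterexample. So the open set
on which the covering property holds contains a point $y$ such that the
restriction $f'$ of $f$ to
$$
\textstyle\bigwedge^{a_1}E_1(y)\otimes\dots\otimes
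\bigwedge^{a_{r-1}}E_{r-1}(y)\otimes\bigwedge^{a_r}E_r
$$
has a value outside $F(y)$. In particular $F(y)\neq F$.

Suppose that $f'$ stays non-zero when $E_r$ is replaced by $E_r(y)$.
The restriction has values in $F(y)$. The dimension of $F$ has dropped
by one and that of each $E_i$ by at most one, so (\ref{eq:hall}) still
holds. This is a smaller counterexample.

Thus $f'$ vanishes when all its arguments vanish at $y$. Choose
$w\in E_r\setminus E_r(y)$ and set $f''(\omega)=f'(\omega\wedge w)$,
where now $\omega$ has only $a_r-1$ factors in the last space, all
taken from $E_r(y)$. Then $f''\neq0$, and $f''$ does not change if an
element of $E_r(y)$ is added to $w$. By (\ref{eq:hall}) we have
$\dim E_r\geq2$, so there is a non-zero $g\in E_r(y)$. If
$g(y')\neq0$, we can add a multiple of $g$ to $w$ to achieve
$w(y')=0$. Hence $f''$ is covered by $\{1,\dots,r\}$. The left-hand
sides of (\ref{eq:hall}) have dropped by one and the right-hand sides
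by at most one. Again we have a smaller counterexample.
\end{proof}

From now on $n\geq3$, and we set
$$
Z=X_n,\quad S'=K[X_1,\dots,X_{n-1}],\quad d=n-2,
$$
$$
h(j)=\dim S'_j=\binom{j+d}{d},\quad h'(j)=h(j)-h(j-1).
$$
We have $S_b=\bigoplus_{i=0}^bZ^iS'_{b-i}$ and call the $i$-th summand
the $i$-th \emph{layer}. Accordingly, $\bigwedge^mS_b$ is the direct
sum of the spaces $\bigotimes_i\bigwedge^{a_i}(Z^iS'_{b-i})$ with
$\sum a_i=m$. We call $a=(a_0,\dots,a_b)$ the \emph{type} of such a
summand, and
$$
A_i=a_i+a_{i+1}+\dots+a_b
$$
its $i$-th \emph{tail}. Let $G$ be the group of the substitutions
$X_j\mapsto X_j+\xi_jZ$, $j<n$, that fix $Z$. The last lemma of this
section is an instance of unitary averaging.

\begin{lem}\label{lem:average}
Let $f$ be a non-zero linear form on $\bigwedge^mS_b$, and let
$\pi_0\leq\dots\leq\pi_b$ be real numbers. Set
$\bar\pi=\sum_i\pi_ih(b-i)/\dim S_b$. Then there is $g\in G$ such that
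$f\circ g$ is non-zero on a type $a$ with $\sum\pi_ia_i\leq m\bar\pi$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the sum of the summands with
$\sum\pi_ia_i\leq m\bar\pi$. Give $S_b$ a $U(n)$-invariant Hermitian
product; the layers are orthogonal. Let $\Pi$ act on the $i$-th layer
by $\pi_i$. By Schur's lemma the average of its $U(n)$-conjugates is
the scalar $\bar\pi$. Extend $\Pi$ to $\bigwedge^mS_b$ as a derivation,
and let $x$ be the vector representing $f$. The average of
$\langle\Pi gx,gx\rangle$ over $g\in U(n)$ is $m\bar\pi\|x\|^2$. So
some $gx$ is not orthogonal to $\mathcal F$, and the Zariski open set
$\{g\in\GL_n:f(g\mathcal F)\neq0\}$ is not empty.

The stabilizer $Q$ of $S'_1$ maps each layer into the sum of that layer
and the lower ones. Since the $\pi_i$ are non-decreasing,
$Q\mathcal F=\mathcal F$. As $GQ$ is dense in $\GL_n$, the open set
meets $G$.
\end{proof}

\section{Koszul cocycles}\label{sec:cocycles}

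For a graded $S$-module $M$ let $C^t(c,M)=\Hom_K(\bigwedge^tS_c,M)$,
with the differential
$$
(\delta v)(w_0\wedge\dots\wedge w_t)=
\sum_i(-1)^iw_i\,v(w_0\wedge\dots\widehat{w_i}\dots\wedge w_t).
$$
We write $H^t(c,M)_j$ for the cohomology of the cochains with values in
$M_j$. Let $N=\dim S_c$, and let $H_i(\mm^c)$ be the Koszul homology of
the $c$-th power of the maximal ideal of $S$. The self-duality of the
Koszul complex gives
$H^t(c,S)_j\cong H_{N-t}(\mm^c)_{(N-t)c+j}$.

Set $L=S[Z^{-1}]/S$. Multiplication by $Z$ is surjective on $L$, with
kernel $S'Z^{-1}$. The complex $C(c,S[Z^{-1}])$ is exact because $Z^c$
acts invertibly. Therefore
\begin{equation}\label{eq:U}
U^t(c,s):=H^t(c,L)_{s-1}\cong H^{t+1}(c,S)_{c+s-1}.
\end{equation}
Since $\beta^T_{i,j}(V_S(c,k))=\dim H_i(\mm^c)_{jc+k}$ by
\cite[Lemma 4.1]{BCR}, we obtain
\begin{equation}\label{eq:betti}
\beta^T_{i,i+1}(V_S(c,k))=\dim U^{N-1-i}(c,k+1).
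\end{equation}
Our goal is to show that $U^t(c,s)=0$ for $t\leq h(c)-h(s)$.

A cochain $v$ with values in $L_{s-1}$ is said to have \emph{level}
$s$. It has a unique expansion
$$
v=\sum_{\sigma\geq s}v_\sigma Z^{s-1-\sigma},\qquad
v_\sigma\in\Hom_K(\textstyle\bigwedge^tS_c,S'_\sigma).
$$
Note that $Zv$ has level $s+1$ and the same coefficients $v_\sigma$ for
$\sigma\geq s+1$. The \emph{support} of $v$ is the set of pairs
$(\sigma,a)$ such that $v_\sigma$ is non-zero on the type $a$. The
\emph{weight} of such a pair is
$$
\sigma+\sum_iia_i\geq0 .
$$
The weight equals $s-1$ minus the degree in $Z$, so it defines a
grading on $U^t(c,s)$. The word \emph{homogeneous} refers to this
grading, and $w(u)$ is the weight of a homogeneous class $u$. We call
$(\sigma,a)$ \emph{admissible} if $a_i=0$ whenever $c-i\leq\sigma$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $U^t(c,-1)\neq0$, then $t\geq h(c)+h(c-1)$.
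\item[(b)] If $s\geq0$ and $U^t(c,s)\neq0$, then $U^t(c,s)$ contains a
non-zero homogeneous class of weight $\leq s+tc/n$.
\item[(c)] Whether an admissible pair belongs to the support of a
cocycle depends only on its class.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By (\ref{eq:U}) there is a non-zero cocycle
$\bigwedge^{t+1}S_c\to S_{c-2}$. Apply the cocycle equation to $t+1$
forms vanishing at $y$ and one form that does not. It shows that Lemma
\ref{lem:green} applies, and so $N-t-1<\dim S_{c-2}$.

(b) The right-hand side of (\ref{eq:U}) is $\Z^n$-graded, of total
degree $s-1-tc$, and the variables can be permuted. Hence some non-zero
class has degree $\geq(s-1-tc)/n$ in $Z$.

(c) Let $v$ be a coboundary and $\omega$ a product of factors
$Z^{i_j}g_j$ with $g_j\in S'_{c-i_j}$. Then $v_\sigma(\omega)$ is a form
of degree $\sigma$ in the ideal generated by the $g_j$. It vanishes if
all $g_j$ have degree $>\sigma$.
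\end{proof}

\begin{prop}\label{prop:exchange}
Let $v$ be a cocycle of level $s$, and let $(\sigma,a)$ be in its
support.
\begin{enumerate}
\item[(a)] There is an $i$ with $a_i>0$ and $A_i>h(c-i)-h(\sigma)$.
\item[(b)] Let $a_l>0$, and suppose that
$$
\sum_{j\geq i,\ j\neq l}a_j\leq h(c-i)-h(\sigma)
\quad\text{for all }i\neq l\text{ with }a_i>0 .
$$
Let $0\leq l'\leq c$ and $\sigma'=\sigma+l-l'\geq s$, and let $a'$
arise from $a$ by moving one factor from layer $l$ to layer $l'$. Then
$(\sigma',a')$ is in the support of $v$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify the $i$-th layer with $S'_{c-i}$, a space of functions on
$K^{n-1}$. For $0\neq y\in K^{n-1}$ choose $F\in S'_c$ with $F(y)=1$.
We substitute $y$ for $(X_1,\dots,X_{n-1})$ in the cocycle equation,
which yields identities in $K[Z,Z^{-1}]/K[Z]$.

If all $t$ factors of $\omega$ vanish at $y$, the equation for
$F\wedge\omega$ gives $v_\sigma(\omega)(y)=0$. So the restriction of
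$v_\sigma$ to the type $a$ is covered by the set of all layers, and
Lemma \ref{lem:hall} gives (a).

If $\tau$ has $t-1$ factors, all vanishing at $y$, and $g\in S'_{c-i}$,
the equation for $F\wedge Z^ig\wedge\tau$ gives
\begin{equation}\label{eq:exchange}
v_\rho(Z^ig\wedge\tau)(y)=g(y)\,v_{\rho+i}(F\wedge\tau)(y)
\qquad\text{for all }\rho\geq s .
\end{equation}
Under the hypothesis of (b), the restriction of $v_\sigma$ to the type
$a$ is not covered by the layers different from $l$. Otherwise we could
fix the arguments in layer $l$ and contradict Lemma \ref{lem:hall}. So
there are $y\neq0$ and a decomposable $\omega$ of type $a$ with
$v_\sigma(\omega)(y)\neq0$, whose factors outside layer $l$ vanish at
$y$. After a change of basis in layer $l$ we have
$\omega=Z^lg\wedge\tau$, where all factors of $\tau$ vanish at $y$. By
(\ref{eq:exchange}), $v_{\sigma+l}(F\wedge\tau)(y)\neq0$. Using
(\ref{eq:exchange}) once more we get
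$v_{\sigma'}(Z^{l'}g'\wedge\tau)(y)\neq0$ for every $g'\in S'_{c-l'}$
with $g'(y)\neq0$.
\end{proof}

\section{Lowering the Veronese degree}\label{sec:lowering}

In this section $n\geq4$, so that $d\geq2$. We assume that the desired
vanishing holds for the ring $S'$. By (\ref{eq:U}) this means that, for
every $s\geq0$ and $c\gg0$,
\begin{equation}\label{eq:ind}
\parbox{0.8\textwidth}{every cocycle $\bigwedge^{j+1}S'_c\to
S'_{c+s-1}$ of the Koszul complex over $S'$ with $j\leq h'(c)-h'(s)$ is
a coboundary.}
\end{equation}
The constants in $O(\cdot)$, and the meaning of $c\gg0$, depend only on
$n$ and $s$.

Write $S_c=ZS_{c-1}\oplus S'_c$, and let $v^{[m]}$ be the component of
$v\in C^t(c,L)$ on
$\bigwedge^m(ZS_{c-1})\otimes\bigwedge^{t-m}S'_c$. We have
$\delta=\delta'+Z\delta''$. Here $\delta'$ and $\delta''$ are the
anticommuting Koszul differentials for $S'_c$ and $S_{c-1}$; the first
preserves $m$ and the second raises it by one. The \emph{top index} of
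$v\neq0$ is the largest $m$ with $v^{[m]}\neq0$. If $v$ is a cocycle
with top index $m$, then
\begin{equation}\label{eq:top}
Z\delta''v^{[m]}=0,\qquad \delta'v^{[m]}+Z\delta''v^{[m-1]}=0 .
\end{equation}

Let $u\in U^t(c,s)$ be a non-zero homogeneous class. Its \emph{excess}
is
$$
e(u)=t-h(c).
$$
We call $u$ \emph{terminal} if it has a homogeneous representative $v$,
with top index $m$, such that $Zv^{[m]}=0$. A non-zero class
$u'\in U^m(c-1,s')$ of weight $w(u)-m$ is a \emph{successor} of $u$ if
there are a representative $v$ of $u$ with top index $m$, a
representative $v'$ of $u'$, and $\omega\in\bigwedge^{t-m}S'_c$ such
that, with $\bar s=\max(s,s')$,
\begin{equation}\label{eq:succ}
Z^{\bar s-s'}v'(\tau)=Z^{\bar s-s}v(Z\tau\wedge\omega)
\qquad\text{for all }\tau\in\textstyle\bigwedge^mS_{c-1}.
\end{equation}
Here $Z\tau$ arises from $\tau$ by multiplying every factor by $Z$. For
every successor we have
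\begin{equation}\label{eq:excess}
e(u')=e(u)+h'(c)-(t-m)\leq e(u)+h'(c).
\end{equation}

The group $G$ acts on the cochains by $(gv)(\omega)=g\,v(g^{-1}\omega)$,
commuting with $\delta$. By Lemma \ref{lem:basic}(c) it makes sense to
say that an admissible pair is in the support of a class.

\begin{lem}\label{lem:link}
Let $u'$ be a successor of $u$ as above, $g\in G$ and
$\max(s,s')\leq\sigma<c$. If the admissible pair $(\sigma,a')$ is in
the support of $gu'$, then the admissible pair $(\sigma,(t-m,a'))$ is
in the support of $gu$.
\end{lem}

\begin{proof}
The element $g^{-1}\omega-\omega$ is a sum of products that have a
factor divisible by $Z$. Since $v$ has top index $m$, it follows that
\begin{equation}\label{eq:g}
(gv)(Z\tau\wedge\omega)=g\,v(Zg^{-1}\tau\wedge\omega).
\end{equation}
Hence (\ref{eq:succ}) holds for $gv$ and $gv'$ as well. Now compare the
coefficients with index $\sigma$.
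\end{proof}

\begin{lem}\label{lem:step}
Let $s\geq0$. There is a constant $C$ such that the following hold for
$c\gg0$ and every non-zero homogeneous $u\in U^t(c,s)$.
\begin{enumerate}
\item[(a)] The class $u$ is terminal or has a successor of level $s+1$.
\item[(b)] Suppose that $w(u)>(c+1)e(u)+Cc^d$. Then $u$ is not
terminal. It has a successor of level $s-1$, or a successor $u'$ of
level $s$ with $e(u')\leq e(u)+h'(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
All cochains in this proof are chosen homogeneous. Take a
representative $v$ whose top index $m$ is as small as possible.

(a) By (\ref{eq:top}), each map $\tau\mapsto Zv(Z\tau\wedge\omega)$ is
a cocycle in $C^m(c-1,L)$. If one of them is not a coboundary, it
defines a successor of level $s+1$. Otherwise, since $Z$ is surjective
on $L$, we can write $Zv^{[m]}=Z^2\delta''y$ with $y=y^{[m-1]}$. The
cocycle $v-\delta y$ still has top index $m$ by minimality, and its top
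component is killed by $Z$. So $u$ is terminal.

(b) We first give two conditions that imply
\begin{equation}\label{eq:light}
w(u)\leq(c+1)e(u)+O(c^d).
\end{equation}
Let $x$ be a cochain of level $s$ or $s-1$ and weight $w(u)$, and set
$\eta=\delta''x^{[m]}$. The first condition is
\begin{equation}\label{eq:eta}
\eta\neq0,\qquad Z\eta=0,\qquad\delta'\eta=0 .
\end{equation}
In this case $\eta$ has values in $S'_jZ^{-1}$ with $j\leq c+s-1$, and
it is a cocycle for both $\delta'$ and $\delta''$. Take a non-zero
component of $\eta$ with $b_0$ arguments in $S'_c$, $b_1$ arguments in
$S'_{c-1}$ and $b_2$ arguments in $ZS_{c-2}$, where $b_0+b_1+b_2=t+1$.
The two cocycle equations show that it is covered by $S'_c$ and also by
$S'_{c-1}$. Lemma \ref{lem:green} gives
$$
h(c)-b_0+h(c-1)-b_1<h(c+s-1),
$$
and so $b_2\leq e(u)+O(c^{d-1})$. Let $i_0,\dots,i_m$ be the layers in
$S_{c-1}$ of the arguments of a non-zero value of this component. By
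the definition of $\delta''$, the weight of $x$ is its level plus
$m+i_0+\dots+i_m$. Hence $w(u)\leq s+t+cb_2$, and (\ref{eq:light})
follows.

The second condition is that $u$ is terminal. Let $x$ be a
representative with top index $m_0$ and $Zx^{[m_0]}=0$, and put
$\eta=\delta''x^{[m_0]}$. By (\ref{eq:top}), $Z\eta=0$ and
$\delta'\eta=0$. If $\eta\neq0$, the preceding argument applies. If
$\eta=0$, then $x^{[m_0]}$ has values in $S'_sZ^{-1}$ and is covered by
$S'_{c-1}$. By Lemma \ref{lem:green}, each of its non-zero components
has more than $h(c-1)-h(s)$ arguments in $S'_{c-1}$. Again at most
$e(u)+O(c^{d-1})$ arguments lie in $ZS_{c-2}$, and (\ref{eq:light})
follows.

Now choose $C$ so large that the hypothesis of (b) excludes both
conditions. Then $u$ is not terminal. By (\ref{eq:top}),
$\delta''v^{[m]}$ is killed by $Z$ and $\delta'$, so it is zero. Thus
all maps $v'_\omega(\tau)=v(Z\tau\wedge\omega)$ are cocycles. If they
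were all coboundaries, then $v^{[m]}=Z\delta''y$ with $y=y^{[m-1]}$,
and $v-\delta y$ would contradict the minimality of $m$. So some
$v'_\omega$ defines a successor of level $s$. If $t-m>h'(c)-h'(s)$, we
are done by (\ref{eq:excess}).

Assume that $t-m\leq h'(c)-h'(s)$. Write $v=Zx$ with $x$ of level $s-1$
and top index $m$. Then $\delta x$ has values in $S'_{c+s-1}Z^{-1}$.
Its component $(\delta x)^{[m]}$ is a $\delta'$-cocycle with $t-m+1$
arguments in $S'_c$. By (\ref{eq:ind}) it equals $\delta'\zeta$ for some
$\zeta=\zeta^{[m]}$ with $Z\zeta=0$. Replacing $x$ by $x-\zeta$ we may
assume that
$$
\delta'x^{[m]}+Z\delta''x^{[m-1]}=0 .
$$
Then $\eta=\delta''x^{[m]}$ satisfies $\delta'\eta=0$ and
$Z\eta=\delta''v^{[m]}=0$. As (\ref{eq:eta}) is excluded, $\eta=0$. So
$\tau\mapsto x(Z\tau\wedge\omega)$ is a cocycle. Its product with $Z$
is $v'_\omega$, hence it is not a coboundary. It defines a successor of
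level $s-1$.
\end{proof}

\begin{cor}\label{cor:rough}
Let $s\geq0$. If $U^t(c,s)\neq0$, then $t\geq h(c)-O(c^{d-1})$.
\end{cor}

\begin{proof}
Let $\varphi_s(c)$ be the maximum of $0$ and the numbers $h(c)-t$ with
$U^t(c,s)\neq0$. Then $\varphi_{-1}=0$ by Lemma \ref{lem:basic}(a).
Since weights are non-negative, Lemma \ref{lem:step}(b) and
(\ref{eq:excess}) give
$$
\varphi_s(c)\leq\max\{Cc^{d-1},\ \varphi_s(c-1)+h'(s),\
\varphi_{s-1}(c-1)+h'(c)\}
$$
for $c\gg0$. As $d\geq2$, the claim follows by induction on $s$.
\end{proof}

We now construct a pair in the support of a cocycle that almost
contradicts Proposition \ref{prop:exchange}(a). Set $J=c^{1-1/(2d)}$.

\begin{prop}\label{prop:start}
Let $s\geq0$, $c\gg0$, $t\leq h(c)$ and $U^t(c,s)\neq0$. Then there are
a cocycle in $C^t(c,L)$ of level $s$, a pair $(\sigma,a)$ in its
support with $\sigma=O(1)$, and an index $p\leq c/2+O(1)$ such that
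\begin{enumerate}
\item[(i)] $A_i=h(c-i)+O(c^{d-1})$ for $i\leq p$;
\item[(ii)] $\sum_{i>p}A_i=O(c^d)$;
\item[(iii)] $A_i\leq\theta h(c-i)$ for $c-i\leq J$, where
$\theta=O(c^{-1/(2d)})$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:basic}(b) there is a non-zero homogeneous
$u_0\in U^t(c,s)$ with $w(u_0)\leq s+ch(c)/(d+2)$. We construct a chain
of successors $u_i\in U^{t_i}(c-i,s_i)$. It satisfies $t_i\leq h(c)$
and $w(u_i)=w(u_{i-1})-t_i$. Set
$$
e=ch'(s)+(2s+1)h'(c)=O(c^{d-1}).
$$
Choose $W=O(c^d)$ such that Lemma \ref{lem:step}(b) applies to all
classes of weight $>W$ that have Veronese degree between $c/3$ and $c$,
level between $0$ and $2s$, and excess $\leq e$.

\emph{First stage.} As long as $i<\lfloor c/2\rfloor$ and
$w(u_i)>W+(s+1)h(c)$, we take the successor given by Lemma
\ref{lem:step}(b). A step that preserves the level raises the excess by
at most $h'(s)$, and a step that lowers the level raises it by at most
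$h'(c)$. The level never reaches $-1$, since by Lemma
\ref{lem:basic}(a) a class of level $-1$ has excess at least
$h(c-i-1)>e$. So $0\leq s_i\leq s$ and $e(u_i)\leq ch'(s)+sh'(c)$
throughout, and the lemma does apply.

This stage ends before $i=\lfloor c/2\rfloor$. Otherwise Corollary
\ref{cor:rough} would give
$$
\frac{c^{d+1}}{(d+2)\,d!}+O(c^d)\geq w(u_0)\geq
\sum_{i=1}^{\lfloor c/2\rfloor}t_i\geq
(1-2^{-d-1})\frac{c^{d+1}}{(d+1)!}-O(c^d).
$$
This is impossible for $c\gg0$, because $2^{d+1}>d+2$.

\emph{Second stage.} We continue with successors that raise the level
by one, as in Lemma \ref{lem:step}(a), until we reach a terminal class
$u_p$. The weight at the start of this stage is $O(c^d)$. By Corollary
\ref{cor:rough}, each of any fixed number of steps lowers it by at
least $h(\lfloor c/3\rfloor)$ when $c\gg0$. So the stage has $O(1)$
steps. Hence $p\leq c/2+O(1)$, the level $\sigma=s_p$ is $O(1)$, and
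all excesses are at most $O(c^{d-1})$.

We claim that $\sigma\geq s_i$ for all $i$. It suffices to show
$\sigma\geq s$, which is clear if the first stage has no step.
Otherwise the second stage starts with weight $>W+sh(c)$. Each of its
first $s$ classes then has weight $>W$, level $\leq2s$ and excess
$\leq e$, and so is not terminal. This proves the claim.

\emph{Choice of the type.} Let $v$ be a homogeneous representative of
$u_p$ with top index $m$ and $Zv^{[m]}=0$, and set $b=c-p-1$. For a
suitable $\omega$, the map $\tau\mapsto v(Z\tau\wedge\omega)$ on
$\bigwedge^mS_b$ is non-zero. Its values lie in $S'_\sigma Z^{-1}$, on
which $G$ acts trivially. Apply Lemma \ref{lem:average} to a non-zero
coordinate of this map, with $\pi_i=1/h(b-i)$ for $b-i\leq J$ and
$\pi_i=0$ otherwise. In view of (\ref{eq:g}) we obtain $g\in G$ and a
type $a'$ such that $(\sigma,(t_p-m,a'))$ is in the support of $gv$ and
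\begin{equation}\label{eq:theta}
\sum_{b-i\leq J}\frac{a'_i}{h(b-i)}\leq\theta:=\frac{h(c)(J+1)}{\dim S_b}
=O(c^{-1/(2d)}).
\end{equation}
Since $\theta h(\sigma)<1$, this pair is admissible. Applying Lemma
\ref{lem:link} $p$ times, we find that $(\sigma,a)$ is in the support
of $gu_0$, where
$$
a=(t_0-t_1,\dots,t_{p-1}-t_p,\ t_p-m,\ a').
$$

For $i\leq p$ we have $A_i=t_i$. So (i) follows from the bound on the
excesses and Corollary \ref{cor:rough}. An element of $G$ maps each
layer into the sum of that layer and the higher ones. Therefore
$$
\sum_{i>p}A_i=m+\sum_iia'_i\leq w(u_p)=O(c^d),
$$
which is (ii). Finally, (iii) follows from (\ref{eq:theta}), because
$h$ is increasing.
\end{proof}

\section{The linear strand of Veronese subrings of polynomial rings}
\label{sec:strand}

We will use two facts about $H_i(\mm^c)$. The first is Green's theorem
\cite{G2} in the form \cite[Corollary 3.7]{BCR}, and the second is the
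duality \cite[Proposition 4.4]{BCR}:
\begin{gather}
H_i(\mm^c)_{ic+j}=0\quad\text{for }j\geq i+c,\label{eq:green}\\
\dim H_i(\mm^c)_j=\dim H_{N-n-i}(\mm^c)_{Nc-n-j}.\label{eq:dual}
\end{gather}

\begin{thm}\label{thm:vanishing}
Let $n\geq3$ and $s\geq0$. For $c\gg0$ one has $U^t(c,s)=0$ for all
$t\leq h(c)-h(s)$.
\end{thm}

\begin{proof}
We use induction on $n$. Let $n=3$. By (\ref{eq:U}) and
(\ref{eq:dual}), $U^t(c,s)$ has the dimension of
$H_{t-2}(\mm^c)_{(t-2)c+2c-s-2}$. By (\ref{eq:green}) this vanishes for
$t\leq c-s=h(c)-h(s)$.

Let $n\geq4$, so that Section \ref{sec:lowering} applies. Suppose that
$U^t(c,s)\neq0$ for some $t\leq h(c)-h(s)$, and take a cocycle $v$, a
pair $(\sigma,a)$ and an index $p$ as in Proposition \ref{prop:start}.
Set
$$
r=\lceil\log c\rceil,\qquad H=h(s+r),\qquad \mu=h(\lceil c/6\rceil).
$$
We call an index $i$ \emph{safe} for a type if $A_i=0$ or
$A_i\leq h(c-i)-H$. We will move factors until we reach a pair $(s,a)$
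in the support of $v$ for which all indices $i\geq1$ are safe. As
$A_0=t\leq h(c)-h(s)$, this contradicts Proposition
\ref{prop:exchange}(a).

\emph{The initial type.} By (ii) there is a constant $\rho$ with
$A_{p+\rho}\leq\mu/4$, and by (i) we have $A_p\geq\mu$. So there is a
largest index $P$ with $p\leq P<p+\rho$ and $a_P\geq\mu/(4\rho)$, and
it satisfies $A_{P+1}\leq\mu/2$. We record three properties.

\begin{enumerate}
\item[(1)] Every index $i$ with $P<i\leq5c/6$ is safe, and remains so
if $A_i$ grows by at most $\mu/4$. Indeed, $h(c-i)\geq\mu$ and
$H\leq\mu/4$.
\item[(2)] Every index $i>5c/6$ is safe. Indeed, $A_i=O(c^{d-1})$ by
(ii). This suffices if $c-i>J$, for then $h(c-i)\geq c^{d-1/2}/d!$. If
$c-i\leq J$ and $A_i>0$, then (iii) gives $h(c-i)\geq1/\theta\geq2H$
and $A_i\leq h(c-i)/2$.
\item[(3)] There is a positive integer $V=O(c^{d-1})$ with
$A_i\leq h(c-i)-H+V$ for all $i\leq P$. This follows from (i), since
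$P-p=O(1)$.
\end{enumerate}

\emph{The rule for moving.} Consider a pair $(\sigma,a)$ in the support
with $\sigma\leq s+r$, for which (3) holds and all indices $>P$ are
safe. If $a_l\geq V$ and all indices $>l$ are safe, then the hypothesis
of Proposition \ref{prop:exchange}(b) holds for $l$. So we may move one
factor out of layer $l$. A move down by $\ell$ layers raises $\sigma$ by
$\ell$. A move up by $\ell$ layers lowers $\sigma$ by $\ell$, and is
allowed if $\sigma-\ell\geq s$.

\emph{The moves.} First move one factor up from layer $P$ by
$\sigma-s\leq r$ layers, so that $\sigma=s$. Write $P=jr+\ell$ with
$0\leq\ell<r$, and carry out the following moves down.
\begin{itemize}
\item If $\ell>0$, move $(j+1)V$ factors from layer $P$ to layer $jr$.
\item For $k=j,j-1,\dots,1$, move $kV$ factors from layer $kr$ to layer
$(k-1)r$.
\end{itemize}
Each single move down is followed at once by a move up of the same
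length, which restores $\sigma=s$. The moves up of length $\ell$ start
from layer $P$. Those of length $r$ are taken in order from the
following list, in which $B=\lfloor\mu/(8\rho)\rfloor$.
\begin{itemize}
\item For $k=0,1,\dots,\lfloor c/(6r)\rfloor-1$, move $B-kV$ factors
from layer $P+kr$ to layer $P+(k+1)r$.
\end{itemize}

\emph{All these moves are allowed.} We have $cV/r=o(c^d)$, whereas $B$
has order $c^d$. So the list contains at least a constant times
$c^{d+1}/r$ moves. There are only $O(j^2V)=O(c^{d+1}/r^2)$ moves down
of length $r$, and hence the list is not exhausted.

Layer $P$ loses at most $B+o(c^d)$ factors, so it always contains at
least $V$. Every other layer from which we move has first received $V$
more factors than it gives away.

The moves up change only tails $A_i$ with $P<i\leq5c/6$, and raise each
of them by at most $B+o(c^d)\leq\mu/4$ in total. By (1) and (2), all
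indices $>P$ stay safe. The moves down only lower tails $A_i$ with
$i\leq P$, so (3) persists. When we move down from layer $kr$, every
tail $A_i$ with $kr<i\leq P$ has already been lowered by at least $V$,
so $i$ is safe by (3). Thus the rule applies at each step.

At the end every tail $A_i$ with $1\leq i\leq P$ has been lowered by at
least $V$. All indices $i\geq1$ are safe and $\sigma=s$, which is the
desired contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $\chara K=0$, $n\geq3$ and $k\geq0$. There is a number $c_0(n,k)$
such that, for all $c\geq c_0(n,k)$,
$$
\beta^T_{i,i+1}(V_S(c,k))\neq0\iff
k+1\leq i\leq\binom{n+c-2}{n-1}+\binom{n+k-1}{n-2}-2 .
$$
In particular, $\lin(S^{(c)})=\binom{n+c-2}{n-1}+n-3$ for $c\gg0$.
\end{thm}

\begin{proof}
The non-vanishing is the theorem of Ein and Lazarsfeld quoted in
(\ref{range}). The vanishing for $i\leq k$ is (\ref{eq:green}). By
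(\ref{eq:betti}) and Theorem \ref{thm:vanishing}, the Betti number also
vanishes if $N-1-i\leq h(c)-h(k+1)$. As $N-h(c)=\binom{n+c-2}{n-1}$ and
$h(k+1)=\binom{n+k-1}{n-2}$, this is the condition that $i$ exceeds the
upper bound.
\end{proof}

For threefolds we obtain:

\begin{cor}\label{cor:P3}
Let $\chara K=0$, $n=4$ and $c\gg0$. The largest $i$ with
$\beta^T_{i,i+q}(S^{(c)})\neq0$ is
$$
\binom{c+2}{3}+1,\qquad\binom{c+3}{3}-c-1,\qquad\binom{c+3}{3}-4
$$
for $q=1,2,3$, respectively, as conjectured by Ein and Lazarsfeld.
\end{cor}

\begin{proof}
These entries are non-zero by \cite[Theorem 2.1]{EL3}. The case $q=1$
is Theorem \ref{thm:main}. For $q=2$, (\ref{eq:dual}) and
(\ref{eq:green}) give vanishing when $2c-4\geq(N-4-i)+c$, that is, when
$i\geq N-c$. For $q=3$, note that $S^{(c)}$ is Cohen-Macaulay and hence
has projective dimension $N-4$.
\end{proof}

\begin{rem}
The characteristic of $K$ enters the proof of Theorem
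\ref{thm:vanishing} only through Lemma \ref{lem:average}. We have made
no attempt to estimate $c_0(n,k)$. The conjecture of Ein and Lazarsfeld
predicts that $c\geq k+2$ is enough, and our argument does not reach
this range.
\end{rem}

\end{document}
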